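# Identifying the Discount Function and Naivety in Dynamic Discrete Choice Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Variables that shift state transitions, but not current utilities, are widely used to learn about time preferences. We show that such variation can identify much more than a discount factor. In our stationary model, the discount function, the discount function that the agent attributes to her future selves, and the distribution of utility in each state are all unknown and nonparametric. No reference utility is fixed. Suppose that there are at least four states, that the surplus function is analytic, and that the transition probabilities vary over an open set, however small. Then, whenever choices respond, both discount functions are point identified. So are mean utilities and the distribution of utility contrasts, up to the origin and unit of utility. This holds under any equilibrium selection, and one generic scalar excluded variable provides enough variation. For sophisticated agents, analyticity can be dropped or, in entry and stopping problems, the variation can be confined to an exogenous state. Finally, we derive distribution-free restrictions that test quasi-hyperbolic discounting and time consistency.

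## 1 Introduction

The effects of a deadline, a commitment contract, or an upfront subsidy depend on how agents discount the future and on whether they foresee how they will discount it later. Choices made in one stationary environment do not even reveal a geometric discount factor (Rust, 1994; Magnac and Thesmar, 2002). Abbring and Daljord (2020a) showed that an exclusion restriction on utility narrows that factor to a discrete set.

Their analysis takes three things as known: the form of the discount function, the distribution of the utility shocks, and the utility of a reference choice. Each of these matters. Geometric discounting is often rejected (Frederick et al., 2002), and the reference utility affects counterfactuals (Norets and Tang, 2014). In task completion problems, conclusions about present bias can be driven entirely by the assumed distribution (Heidhues and Strack, 2021). One may therefore wonder whether exclusion restrictions identify time preferences or merely a parameter of an assumed specification.

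In this paper, we drop all three assumptions and also let the agent be wrong about her future selves. Section 2 presents the model. The agent has an arbitrary summable discount function and believes that she will later use another, equally arbitrary one. Her utilities are drawn from an unknown distribution that may change freely with the state. An excluded variable, such as a market or a policy regime, shifts only the state transition probabilities.

Section 3 gives our main result, Theorem 2. With at least four states and an analytic surplus function, choices under an open set of transition probabilities identify the whole model, provided that they respond at all. They can only fail to respond if every state offers the same expected maximal current utility. We then consider entry and stopping problems in which the excluded variable shifts only an exogenous process. There too, it identifies the entire discount function of a sophisticated agent.

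In Section 4, we turn to empirical content. Quasi-hyperbolic discounting holds exactly when an observable matrix of choice responses has rank one. A proportionality restriction on the same matrix detects present bias. Neither restriction involves the distribution of utility.

An open set of transition probabilities is a lot of variation, and Section 5 reduces it. One scalar excluded variable suffices if its effect on the transition probabilities is generic. In a model with $d$ parameters, almost any $2d+1$ regimes suffice. Abbring and Daljord (2020a) objected to generic identification because the exceptional set may contain important preferences and has no economic description. Our genericity conditions concern only the observed transition probabilities. Once they hold, all preferences outside the class just described are identified.

Our main contribution is thus to identify discounting and naivety jointly, without a parametric form for either or for utility. The literature has taken up these problems in parts. For geometric discounting and known shock distributions, Hao et al. (2026) replaced the reference utility by shape restrictions, and Liu and Lin (2026) used a finite window of dates. Norets and Tang (2014), Chen (2017), and Buchholz et al. (2021) allowed for unknown distributions, but kept geometric discounting.

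Fang and Wang (2015) introduced the stationary model with partially naive quasi-hyperbolic discounting. Abbring and Daljord (2020b) showed that its identification argument fails and posed the model's identification as an open question. Abbring et al. (2020) bounded the number of quasi-hyperbolic discount functions that rationalize the logit choices of a sophisticated agent. Levy and Schiraldi (2020) identified time preferences from history dependence, and Mahajan et al. (2020) identified partial naivety in a three-period model. Closest to our aim, Daljord et al. (2019) identified a nonparametric discount function in a finite horizon model with a terminating action and a known shock distribution. Theorem 2 needs none of these three features.

Variation in transition probabilities is itself a familiar source of identification. Tang (2009) used it to study payoffs, as did Amin and Singh (2016), Cao et al. (2021), and Rolland et al. (2022) in inverse reinforcement learning. All of them assumed geometric discounting.

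## 2 Model

Time is discrete and the horizon is infinite. In each period, the agent observes a state $x\in\{1,\dots,J\}$ and a utility vector $U\in\mathbb R^K$, with $J,K\ge2$. Given $x$, the vector $U$ is independent of the past and has an unknown distribution with a finite mean. The agent chooses $k\in\{1,\dots,K\}$ and collects $U_k$. The next state is drawn, independently of $U$, from row $Q_k(x)$ of a transition matrix $Q_k$ that she knows. This includes the additive specification $U_k=u_k(x)+\varepsilon_k$, but does not impose it.

Utility enters through the surplus function
$$
W_x(w)=\mathbb E\big[\max\{U_1+w_1,\dots,U_{K-1}+w_{K-1},U_K\}\mid x\big],\qquad w\in\mathbb R^{K-1}. \tag{1}
$$
It determines, and is determined by, the mean of $U_K$ and the joint distribution of the contrasts $U_k-U_K$ in state $x$.

**Assumption 1.** Each $W_x$ is twice continuously differentiable, with a positive definite Hessian $H_x$.

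**Assumption 2.** Each $W_x$ is real analytic.

Both assumptions hold if $U$ is the sum of an arbitrary integrable random vector and independent type-1 extreme value shocks with a common scale, however small. They therefore admit a dense class of distributions.

At continuation value contrasts $w$, the first $K-1$ choices have probabilities $\sigma_x(w)=\nabla W_x(w)$. Under Assumption 1, $\sigma_x$ is injective with a $C^1$ inverse (compare Hotz and Miller, 1993). The expected current utility from these choices is a bounded function $b_x$, with
$$
b_x(w)=W_x(w)-w^\top\sigma_x(w),\qquad \nabla b_x(w)=-H_x(w)w. \tag{2}
$$

The agent gives weight one to current utility and weight $D(t)$ to utility $t$ periods ahead. As in O'Donoghue and Rabin (2001), she believes that her future selves will use possibly different weights $\tilde D(t)$ and will be sophisticated about them. Both sequences are nonnegative, summable, and positive at $t=1,2$. Their generating functions are
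$$
f(\zeta)=\sum_{t\ge1}D(t)\zeta^{t-1},\qquad \tilde f(\zeta)=\sum_{t\ge1}\tilde D(t)\zeta^{t-1}.
$$
The agent is *sophisticated* if $\tilde D=D$. Fang and Wang's model has $D(t)=\beta\delta^t$ and $\tilde D(t)=\tilde\beta\delta^t$.

Only differences in values across states matter. We therefore treat values as elements of $\mathbb V$, the space $\mathbb R^J$ modulo constant vectors, which has dimension $n=J-1$. Its dual $\mathbb V^*$ consists of the row vectors that sum to zero. Let $\mathcal Q$ be the set of laws $Q=(Q_1,\dots,Q_K)$ with positive entries. It is open in an affine space of dimension $N=KJn$. Let $\Delta_x$ have rows $Q_k(x)-Q_K(x)$ for $k<K$. Stacking these gives a linear map $\Delta:\mathbb V\to\mathbb R^m$, with $m=J(K-1)>n$.

Suppose that the agent expects her future selves to act on contrasts $c=(c_1,\dots,c_J)\in\mathbb R^m$. She then expects utility flows $b=b(c)=(b_x(c_x))_x\in\mathbb V$. The transition matrix $M$ that she expects, the continuation values $\tilde V$ that she attributes to her future selves, and her own continuation values $V$ are
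$$
M(x)=Q_K(x)+\sigma_x(c_x)^\top\Delta_x,\qquad \tilde V=\tilde f(M)b,\qquad V=f(M)b. \tag{3}
$$
An *equilibrium* $c$ and its choice probabilities $p$ satisfy
$$
c=\Delta\tilde V,\qquad p_x=\sigma_x(\Delta_xV). \tag{4}
$$
Because $\Delta\tilde V$ is bounded and continuous in $c$, Brouwer's theorem gives an equilibrium. There may be several.

A *structure* is a triple $S=(W,D,\tilde D)$. Throughout, primes mark a second structure. We call $S$ and $S'$ *equivalent* if $D'=D$, $\tilde D'=\tilde D$, and $W'_x(w)=\alpha W_x(w/\alpha)+\alpha_0$ for all $x$ and some constants $\alpha>0$ and $\alpha_0$. Equivalent structures differ only in the unit and origin of utility.

## 3 Identification

### 3.1 Abbring and Daljord's result

With logit shocks, $u_K=0$, and $D(t)=\tilde D(t)=\delta^t$, the model gives
$$
u_k=\ln \mathbf p_k-\ln \mathbf p_K+\delta(Q_k-Q_K)(I-\delta Q_K)^{-1}\ln \mathbf p_K, \tag{5}
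$$
where $\mathbf p_k$ stacks the probabilities of choice $k$. Abbring and Daljord (2020a) equated two utilities in (5) and studied the resulting equation in $\delta$.

We cannot concentrate our model in this way. The functions $\sigma_x$ and $b_x$ are unknown, and $M$ depends on beliefs that need not match any observed behavior. We will instead first recover $V$, then the beliefs, and finally the discount functions.

### 3.2 An excluded variable

Suppose that an observed, time-invariant variable shifts $Q$ over a set $\mathcal O\subseteq\mathcal Q$, but leaves the structure unchanged. The data are the choice probabilities $p(Q)$ for $Q\in\mathcal O$. A structure *rationalizes* them if, at each $Q\in\mathcal O$, one of its equilibria gives $p(Q)$. The selection of equilibria need not be continuous.

Until Section 3.5, we take $\mathcal O$ to be nonempty and open. We call the data *responsive* if $p$ does not take a single value on a dense subset of $\mathcal O$. For continuous $p$, this just says that $p$ is not constant.

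We need two preliminary results. A positive stochastic matrix $M$ acts on $\mathbb V$ with spectral radius below one. Hence $h(M)$ is analytic in $M$ for every power series $h$ with absolutely summable coefficients, which are the only series that we use. Moreover, every sufficiently small linear map of $\mathbb V$ is induced by some such $M$, close to the matrix with all entries $1/J$. In finite dimensions, "generic" means outside a closed null set.

**Lemma 1.** Let $b\in\mathbb V$ be nonzero and let $h_1,\dots,h_q$ be linearly independent power series, with $q\le n$. Then $h_1(M)b,\dots,h_q(M)b$ are linearly independent for generic $M$.

*Proof.* By analyticity, one such $M$ suffices. Choose small $\lambda_1,\dots,\lambda_q$ for which $[h_i(\lambda_j)]$ is nonsingular. Let $M$ have these among its eigenvalues, with an eigenbasis in which $b$ has no zero coordinate. ∎

A *branch* is a $C^1$ family of equilibria $c(Q)$, on a nonempty open set, along which the derivative of $c-\Delta\tilde V$ with respect to $c$ is nonsingular. It is *active* if $V\ne0$ and $\tilde V\neq0$ throughout. Under Assumption 2, branches are analytic. Define
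$$
\mathcal E=\{(c,M,\Delta):\ \tilde V=\tilde f(M)b(c)\ne0,\ \Delta\tilde V=c\},
$$
where $M$ is any positive stochastic matrix and $\Delta$ any linear map from $\mathbb V$ to $\mathbb R^m$.

**Lemma 2.** Suppose that Assumption 1 holds.

(a) Every nonempty open subset of $\mathcal Q$ contains a ball on which finitely many branches give all equilibria.

(b) On a branch with $\tilde V\ne0$, the triple $(c,M,\Delta)$ covers an open subset of $\mathcal E$. In particular, $(c,M)$ covers an open set.

(c) Every branch is active on some nonempty open set, unless $b(0)=0$ and $c\equiv0$.

*Proof.* The map $(c,Q)\mapsto(c,M,\Delta)$ is a $C^1$ change of coordinates with open range, because (3) can be solved for $Q_K$. In the new coordinates, $c-\Delta\tilde V$ has a surjective derivative in $\Delta$ wherever $\tilde V\ne0$. So the equilibria with $\tilde V\ne0$ form an $N$-dimensional $C^1$ manifold that is open in $\mathcal E$. This gives (b). By Sard's theorem, all these equilibria are nonsingular for almost every $Q$.

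An equilibrium with $\tilde V=0$ has $c=0$ and $\tilde f(M)b(0)=0$. If $b(0)\ne0$, Lemma 1 confines this to a null set of $Q$. If $b(0)=0$, this equilibrium is nonsingular, because $\nabla b_x(0)=0$ makes the derivative of $\tilde V$ in $c$ vanish. Equilibria lie in a fixed compact set, so the implicit function theorem now gives (a).

If $\tilde V\equiv0$ on a branch, the preceding paragraph shows that $c\equiv0$ and $b(0)=0$. Otherwise, $\tilde V$ and $b$ are nonzero on an open set. By (b) and Lemma 1, $V$ cannot vanish on all of that set. This gives (c). ∎

### 3.3 Continuation values and sophisticated agents

Transition probabilities enter expected utility linearly, so they supply a scale on which values can be measured. The next lemma exploits this. Its key step is that $m$ value contrasts are generated by only $n<m$ values.

**Lemma 3.** Suppose that $S$ and $S'$ satisfy Assumption 1 and rationalize the same responsive data. After a change in the unit of utility in $S'$, they have active branches on a common open set such that
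$$
V'=V\qquad\text{and}\qquad W'_x=W_x+\kappa_x, \tag{6}
$$
for some constants $\kappa_x$. The second equality holds on a ball that contains all values of $\Delta_xV$. If both structures satisfy Assumption 2, it holds everywhere.

*Proof.* Choose a ball on which the data never equal $(\sigma_x(0))_x$ and Lemma 2(a) applies to both structures. For each pair of branches, consider the set of $Q$ at which both give $p(Q)$. These finitely many sets cover the ball, so one of them is dense in a smaller ball. By continuity, the corresponding branches give the same choice probabilities throughout that ball. By Lemma 2(c), we may shrink it so that the branch of $S$ is active. We may also take $\Delta$ to be injective.

Let $w=\Delta V$ and let $\mathcal L$ be the range of $\Delta$. We claim that, near some value $(w^0,\mathcal L^0)$, the branch attains every pair of an $n$-dimensional subspace $\mathcal L\subset\mathbb R^m$ and a vector $w\in\mathcal L$.

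First, suppose that $V$ and $\tilde V$ are independent at some point $(c^0,M^0,\Delta^0)$. Complete them to a basis of $\mathbb V$ with fixed vectors $v_i$. Given a nearby pair $(w,\mathcal L)$, let $\Pi$ be the orthogonal projection on $\mathcal L$. Set $c=\Pi c^0$ and $M=M^0$, which determine $V$ and $\tilde V$. Define $\Delta$ by
$$
\Delta V=w,\qquad \Delta\tilde V=c,\qquad \Delta v_i=\Pi\Delta^0v_i.
$$
This point of $\mathcal E$ is close to $(c^0,M^0,\Delta^0)$, so it lies on the branch by Lemma 2(b).

Next, suppose that $V=\rho\tilde V$ throughout. Then $\rho$ depends only on $M$. This is clear if $n=1$; if $n\ge2$, Lemma 1 makes $f$ and $\tilde f$ proportional. The same construction works with $c=w/\rho$ and vectors $v_i$ that complete $\tilde V$ to a basis. This proves the claim.

Let $\chi(w)$ have components $\chi_x(w_x)=(\sigma'_x)^{-1}(\sigma_x(w_x))$. Equality of the choice probabilities gives $\chi(w)=\Delta V'\in\mathcal L$. By the claim, $\chi(w)$ lies in every subspace near $\mathcal L^0$ that contains $w$. Since $n<m$, these subspaces intersect in the line through $w$.

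Thus $\chi_x(w_x)=\alpha(w)w_x$ for all $x$, on a product of balls that exclude zero. The scalar $\alpha(w)$ is determined by $w_1$ alone and also by $w_2$ alone, so it is a constant $\alpha$. Differentiating $\sigma'_x(\alpha w_x)=\sigma_x(w_x)$ shows that $\alpha>0$. Injectivity of $\Delta$ gives $V'=\alpha V$. Dividing the utilities in $S'$ by $\alpha$ and integrating gives (6). Because $V'\ne0$, Lemma 2(c) lets us take the branch of $S'$ to be active too. The last statement follows by analytic continuation. ∎

A sophisticated agent's beliefs equal her behavior, so little remains to be done in that case.

**Theorem 1.** Suppose that two sophisticated structures satisfy Assumption 1 and rationalize the same responsive data on an open set. Then they have the same discount function. If they also satisfy Assumption 2, they are equivalent.

*Proof.* On the branches of Lemma 3, $c'=\Delta V'=\Delta V=c$. Hence $M'=M$ and
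$$
f(M)b(c)=f'(M)\big(b(c)+\kappa\big)
$$
on an open set of $(c,M)$. Both sides are analytic in $M$, so we may take $M$ to induce $\lambda I$ on $\mathbb V$ for any small $\lambda$. This gives $(f(\lambda)-f'(\lambda))b(c)=f'(\lambda)\kappa$. By (2), $b$ is not constant on any open set. Therefore $f'=f$, and $\kappa=0$ in $\mathbb V$. The latter says that $\kappa_x$ does not depend on $x$. ∎

### 3.4 Naive agents

Without sophistication, two structures could produce the same values from different beliefs. To rule this out, we study how $V$ responds to the transition probabilities out of one state.

Let $T$ be the shift $(Th)(\zeta)=(h(\zeta)-h(0))/\zeta$. Let $R$ be the span of all $T^if$ and $T^i\tilde f$, $i\ge0$, and let $r\le\infty$ be its dimension. One can think of $r$ as the number of value functions needed to write the agent's problem recursively. It equals one exactly if $D(t)=\beta\delta^t$ and $\tilde D(t)=\tilde\beta\delta^t$ for some $\beta,\tilde\beta>0$ and $\delta\in(0,1)$.

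For $\xi\in\mathbb V^*$, write $h[\xi,x]=\sum_{i\ge0}(\xi M^i)_xT^ih$. The sum converges because $\xi M^i$ vanishes geometrically. Termwise differentiation gives
$$
\xi\,\mathrm d\big(h(M)b\big)=\sum_x\Big\{\mathrm dM(x)\,(Th[\xi,x])(M)b+h[\xi,x](0)\,\mathrm db_x\Big\}.
$$
For $\xi,\eta\in\mathbb V^*$, define
$$
h_x=f[\xi,x]+\tilde f[\eta,x],\qquad a_x=(Th_x)(M)b,\qquad s_x=H_x\Delta_x\big(a_x-h_x(0)\tilde V\big), \tag{7}
$$
with $H_x$, and below $\sigma_x$, evaluated at $c_x$. At an equilibrium, (2) and (3) imply
$$
\mathrm dM(x)=\mathrm dQ_K(x)+\sigma_x^\top\mathrm d\Delta_x+\mathrm dc_x^\top H_x\Delta_x,\qquad \mathrm db_x=-\mathrm dc_x^\top H_x\Delta_x\tilde V,
$$
and so
$$
\xi\,\mathrm dV+\eta\,\mathrm d\tilde V=\sum_x\Big\{\big(\mathrm dQ_K(x)+\sigma_x^\top\mathrm d\Delta_x\big)a_x+s_x^\top\mathrm dc_x\Big\}.
$$
Along a branch, $\mathrm dc_x=\mathrm d\Delta_x\tilde V+\Delta_x\mathrm d\tilde V$. We eliminate $\mathrm d\tilde V$ by letting $\eta$ solve
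$$
\eta=\sum_xs_x^\top\Delta_x. \tag{8}
$$
This linear equation reads $\eta=(\xi\,\partial_cV+\eta\,\partial_c\tilde V)\Delta$, with derivatives taken at fixed $Q$. Its determinant equals $\det(I-\Delta\,\partial_c\tilde V)$, which is nonzero on a branch. So $\eta$, $h_x$, $a_x$, and $s_x$ become linear functions of $\xi$, and
$$
\xi\,\mathrm dV=\sum_x\Big\{\big(\mathrm dQ_K(x)+\sigma_x^\top\mathrm d\Delta_x\big)a_x+s_x^\top\mathrm d\Delta_x\tilde V\Big\}. \tag{9}
$$

The first term in (9) weights the consequences of each choice in state $x$ by the probability with which the agent *expects* to make it. The second is the effect of the induced change in her future selves' choices in that state.

Let $\mathrm{rk}_x$ be the rank of $\xi\mapsto(a_x,h_x(0))$. Then $\mathrm{rk}_x\le r$. If $c_x\ne0$, then $(a_x,h_x(0))$ and $(a_x,s_x)$ determine each other. In that case, $\mathrm{rk}_x$ is also the rank of the derivative of $V$ with respect to the transition probabilities out of $x$. The Appendix proves the following lower bound.

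**Lemma 4.** Suppose that $J\ge4$ and that Assumptions 1 and 2 hold. Then $\mathrm{rk}_x\ge\min\{r,3\}$ for all $x$, on an open and dense subset of any active branch.

We can now prove the main result.

**Theorem 2.** Let $J\ge4$. Suppose that two structures satisfy Assumptions 1 and 2 and rationalize the same responsive data on an open set. Then they are equivalent.

*Proof.* Take the branches of Lemma 3, so that $V'=V$ and $\sigma'_x=\sigma_x$. If $c'=c$, the proof of Theorem 1 gives $f'=f$ and $\kappa=0$ in $\mathbb V$. Injectivity of $\Delta$ then gives $\tilde f'(M)b=\tilde f(M)b$, so that $\tilde f'=\tilde f$ by Lemma 1.

It remains to derive a contradiction if $\tilde V'\ne\tilde V$ on an open set. We shrink this set so that all $c_x$ and $c_x'$ are nonzero, Lemma 4's bound holds for both structures, and any $n$ rows of $\Delta$ are independent. Call $x$ *disputed* if $c_x\ne c'_x$. Because $\Delta(\tilde V-\tilde V')$ has at most $n-1=J-2$ zero entries, at least two states are disputed at each $Q$.

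*Step 1: Both structures have the same $r\le2$.* Comparing (9) across the structures gives $a'_x=a_x$ and
$$
\big(\sigma_x(c_x)-\sigma_x(c'_x)\big)\otimes a_x=s'_x\otimes\tilde V'-s_x\otimes\tilde V. \tag{10}
$$
In a disputed state, the first factor on the left is nonzero. Hence, for all $\xi$:

(i) If $\tilde V$ and $\tilde V'$ are parallel, $a_x$ is a multiple of $\tilde V$.

(ii) Otherwise, $a_x=\nu\tilde V+\nu'\tilde V'$ and $s_x=-\nu\,(\sigma_x(c_x)-\sigma_x(c'_x))$ for some scalars $\nu$ and $\nu'$.

In both cases, $\mathrm{rk}_x\le2$. By Lemma 4, $r=\mathrm{rk}_x\le2$, and $h_x$ covers all of $R$ as $\xi$ varies. The same applies to $S'$, and $r'=r$ because $V$ determines $\mathrm{rk}_x$.

By Lemma 1, we may now take $h\mapsto h(M)b$ to be injective on $R$, and likewise for $S'$. If $r=2$, its image $R(M)b$ is a plane that contains $\tilde V$. On $\mathcal E$, the value of $\Delta$ at a second basis vector of this plane is unrestricted. So we may also take $(\Delta_x,\Delta_y)$ to be injective on $R(M)b$ for all $x\ne y$.

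*Step 2: $\tilde V$ and $\tilde V'$ are parallel.* If $r=1$, the values of $a_x$ fill the line through $\tilde V$. They also fill the line through $\tilde V'$, so these lines coincide.

Let $r=2$ and suppose that case (ii) applies. Then $h\mapsto(Th)(M)b$ maps $R$ into the span of $\tilde V$ and $\tilde V'$. Some nonzero $h\in R$ therefore has $(Th)(M)b=\nu'\tilde V'$. In each disputed state, choose $\xi$ so that $h_x=h$. By (ii), $s_x=0$, that is,
$$
\Delta_x\big(\nu'\tilde V'-h(0)\tilde V\big)=0 .
$$
The vector in parentheses lies in $R(M)b$, and two states are disputed, so it is zero. Thus $\nu'=h(0)=0$. It follows that $Th=0$ and $h=0$, a contradiction.

*Step 3: $\tilde V'=\rho\tilde V$ for a constant $\rho>0$.* By Step 2, $\tilde V'=\rho\tilde V$ and $c'=\rho c$ for some function $\rho$ of $Q$. By (i) and injectivity, $T$ maps $R$ into the span of $\tilde f$. Because the first two discount weights are positive, this implies
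$$
\tilde f(\zeta)=\frac{\tilde\beta\delta}{1-\delta\zeta},\qquad f=\tau+\mu\tilde f,
$$
for constants $\tilde\beta>0$, $\delta\in(0,1)$, $\mu>0$, and $\tau$. The same holds for $S'$. So $V=V'$ becomes
$$
(\mu-\mu'\rho)\tilde V=\tau'\big(b(\rho c)+\kappa\big)-\tau b(c).
$$
If $\rho\ne\mu/\mu'$ on an open set, then, for fixed $c$, the values of $\tilde V$ there lie on a smooth curve indexed by $\rho$. However, for fixed $c$, the matrix $M$ covers an open set and $\mathrm d\tilde V=\delta(I-\delta M)^{-1}\mathrm dM\,\tilde V$ is surjective. So $\tilde V$ covers an open subset of $\mathbb V$, which no smooth curve does. Hence $\rho=\mu/\mu'$.

*Step 4: $\rho=1$.* The form of $\tilde f$ gives $\tilde V=\tilde\beta\delta b+\delta M\tilde V$, or
$$
\tilde V/\delta-Q_K\tilde V=\psi(c),\qquad \psi_x(w)=\tilde\beta W_x(w)+(1-\tilde\beta)w^\top\nabla W_x(w). \tag{11}
$$
Subtracting the same equation for $S'$, divided by $\rho$, yields
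$$
(1/\delta-1/\delta')\tilde V=\psi(c)-\psi'(\rho c)/\rho .
$$
Since $\tilde V$ varies for fixed $c$, both sides vanish in $\mathbb V$. The components of the right side are thus equal to each other. They depend on separate arguments, so each is constant, first on an open set and then everywhere by analyticity.

Now expand $W_x$ around zero in homogeneous polynomials. For each degree $j\ge1$ with a nonzero term,
$$
\tilde\beta+j(1-\tilde\beta)=\rho^{j-1}\big[\tilde\beta'+j(1-\tilde\beta')\big].
$$
There are infinitely many such $j$, because a function with a bounded and nonconstant gradient is not a polynomial. The left side and the bracket are affine in $j$ and equal one at $j=1$, so neither vanishes identically. Their ratio cannot grow or decay exponentially. Hence $\rho=1$, which contradicts $\tilde V'\ne\tilde V$. ∎

Theorem 2 places no shape restrictions on $D$ or $\tilde D$ and does not restrict how they differ. Responsiveness is a condition on the data. It also has a simple counterpart in the primitives, because $W_x(0)$ is the expected maximal current utility in state $x$.

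**Corollary 1.** Suppose that $S$ satisfies Assumption 1. If $W_x(0)$ varies with $x$, then all data that $S$ rationalizes on an open set are responsive. If it does not, then $W$ rationalizes the constant data $p_x=\sigma_x(0)$ together with every pair of discount functions.

*Proof.* Note that $b_x(0)=W_x(0)$. Let $b(0)\ne0$. If $p$ took one value on a dense set, some branch would give that value on a ball. By Lemma 2(c), we may take this branch to be active. But the proof of Lemma 3 shows that $\Delta V$ then covers an open set, a contradiction. If instead $b(0)=0$, then $c=0$ is an equilibrium with $V=0$, whatever $Q$, $D$, and $\tilde D$. ∎

### 3.5 Examples

Theorem 1 identifies the discount function without Assumption 2. Our first example shows that Theorem 2 cannot, even if choices are observed under all transition laws.

**Example 1.** Let $K=2$ and let $U_1-U_2$ have a symmetric, continuous, and positive density that equals $1/4$ on $[-1,1]$. Then $W_x(w)=\omega_x+w/2+w^2/8$ for $|w|\le1$, where $\omega_x$ can be set freely through the mean of $U_2$. With quasi-hyperbolic discounting, $V=(\beta/\tilde\beta)\tilde V$. As long as all contrasts lie in $[-1,1]$, (11) becomes
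$$
V=\delta\Big[\beta\omega+\tfrac12(Q_1+Q_2)V+\frac{\tilde\beta(2-\tilde\beta)}{8\beta}(\Delta V)^2\Big],
$$
with the square taken componentwise.

A sophisticated agent with $\beta=\tilde\beta=3/4$ and a fully naive agent with $\beta=4/5$ and $\tilde\beta=1$ both have $\tilde\beta(2-\tilde\beta)/\beta=5/4$. Give them $\delta=0.9$ and the same vector $\beta\omega$, with a difference of $0.01$ between its largest and smallest entries. In the norm defined by this difference, the right side maps the ball of radius $1/4$ into itself. It therefore has a fixed point at which all contrasts lie in $[-1,1]$. So, under every transition law, the two agents have equilibria with the same choice probabilities.

The second example shows that finitely many regimes cannot identify an unrestricted discount function.

**Example 2.** Consider a sophisticated agent with positive discount weights who is observed under finitely many laws. Add to $f$ a small multiple of the product of the characteristic polynomials of the resulting matrices $M$. This changes $D$. By the Cayley–Hamilton theorem, it changes none of the matrices $f(M)$. So $D$ is not identified, even if $W$ is known.

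### 3.6 Extension to exogenous state variables

In many applications, some transitions are fixed by construction and the excluded variable shifts only an exogenous process. Consider a discrete time version of Dixit's (1989) entry and exit problem. The state is $(y,a)$, where $a\in\{1,2\}$ is last period's choice and $y\in\{1,\dots,Y\}$ is an exogenous profit state with a positive transition matrix $P$. Only $P$ differs across markets. Profits, entry costs, scrap values, and their distributions are unknown. Let $p_{y,a}$ be the probability of being active (choice 1).

For a sophisticated firm, the continuation value contrast $c_y$ does not depend on $a$. Define
$$
\theta_y=\sigma_{y,1}(c_y)-\sigma_{y,2}(c_y),\qquad e_y=b_{y,1}(c_y)-b_{y,2}(c_y),
$$
and let $\Theta=\operatorname{diag}(\theta)$. On differences between $a=1$ and $a=2$, the matrix $M$ acts as $A=\Theta P$. So (4) reduces to $c=Pf(A)e$. With $g(\zeta)=\zeta f(\zeta)$, this implies
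$$
g(A)e=\Theta c,\qquad A\mathbf 1=\theta. \tag{12}
$$

**Theorem 3.** Let $Y\ge4$. Suppose that the choice probabilities are continuously differentiable in $P$ near a point at which $p_{y,1}\ne p_{y,2}$ for all $y$ and the derivative of $(p_{y,2})_y$ has rank $Y$. Then all sophisticated structures that satisfy Assumptions 1 and 2 and rationalize the data near this point have the same discount function.

*Proof.* Take two such structures. They share the observed vector $\theta$. Each $c'_y$ is a smooth and strictly increasing function of $c_y$, and $P\mapsto c$ is a submersion.

As a function of $c_y$, the difference $\theta_y$ is analytic, bounded, and nonconstant, since it is somewhere nonzero and vanishes at infinity. By (2), $\mathrm de_y=-c_y\mathrm d\theta_y$. So a linear relation $\alpha_1c_y\theta_y+\alpha_2e_y+\alpha_3\theta_y+\alpha_4=0$ implies
$$
\alpha_1\theta_y+\big[(\alpha_1-\alpha_2)c_y+\alpha_3\big]\,\mathrm d\theta_y/\mathrm dc_y=0 .
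$$
Unless the relation is trivial, this makes $\theta_y$ a polynomial or an exponential, which is impossible. Hence $c_y\theta_y$, $e_y$, $\theta_y$, and $1$ are linearly independent functions. Choosing $c_1,\dots,c_4$ in turn shows that the vectors $\Theta c$, $e$, $\theta$, and $\mathbf 1$ are independent for generic $c$. We shrink the neighborhood so that this holds for both structures.

Fix $c$, and consider the matrices $A$ on the corresponding level set, which has codimension $Y$. In a direction $X$ with $X\mathbf 1=0$, the derivative of $g(A)e$ is
$$
\Phi(X)=\sum_{i,j\ge0}D(i+j+1)A^iXA^je .
$$
For a possibly complex eigenvalue $\lambda$ of $A$, let $u_\lambda=\sum_{i,j\geq 0}D(i+j+1)\lambda^iA^je$. By (12),
$$
(A-\lambda I)u_\lambda=\Theta c-g(\lambda)e,\qquad (A-\lambda I)\mathbf 1=\theta-\lambda\mathbf 1 .
$$
The right sides are independent. So $u_\lambda$ and $\mathbf 1$ are independent, and their span contains no eigenvector for $\lambda$.

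Because $\Phi(AX)=A\Phi(X)$, the range of $\Phi$ is invariant under $A$. If it were a proper subspace, some left eigenvector $\xi$ would annihilate it. Then $\xi Xu_\lambda=0$ for all $X$ with $X\mathbf 1=0$, which would make $u_\lambda$ a multiple of $\mathbf 1$. So $\Phi$ is onto, and its kernel is the tangent space of the level set. The same holds for $\Phi'$. Hence $\ker\Phi=\ker\Phi'$, also after complexification.

For a right eigenvector $v$ and a row vector $\gamma$ with $\gamma\mathbf 1=0$, we have $\Phi(v\gamma)=(\gamma u_\lambda)v$. Equality of the kernels therefore puts $u'_\lambda$ in the span of $u_\lambda$ and $\mathbf 1$. Multiplying by $A-\lambda I$ gives
$$
\Theta c'-g'(\lambda)e'\in\operatorname{span}\{\Theta c-g(\lambda)e,\ \theta-\lambda\mathbf 1\}. \tag{13}
$$
We can also choose $\gamma$ with $\gamma u_\lambda=\gamma\mathbf 1=0$ and $\gamma v\ne0$. The trace of $A$ is thus not constant on the level set. So (13) holds for infinitely many $\lambda$ with $|\lambda|\le\max_y|\theta_y|<1$. Since (13) says that certain minors, analytic in $\lambda$, vanish, it holds for all $|\lambda|<1$.

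At $\lambda=0$, (13) gives $c'=\alpha c+\alpha_0\mathbf 1$. Restrict $c$ to a box on which its entries are distinct. Moving one entry leaves at least two of the pairs $(c_y,c'_y)$ unchanged, so $\alpha>0$ and $\alpha_0$ are constant on the box. Integrating $\mathrm de'_y=-c'_y\mathrm d\theta_y$ gives $e'=\alpha e-\alpha_0\theta+\kappa$ for a constant vector $\kappa$.

Substituting this in (13) shows that the three vectors
$$
\Theta c-g(\lambda)e,\qquad \theta-\lambda\mathbf 1,\qquad \alpha\big(g(\lambda)-g'(\lambda)\big)e+\alpha_0\lambda\big(1+g'(\lambda)\big)\mathbf 1-g'(\lambda)\kappa
$$
are dependent for all $c$ in the box. If $g(\lambda)\ne g'(\lambda)$, their $y$-th entries would be independent functions of $c_y$ for every $y$, and some $c$ would make the vectors independent. Hence $g'=g$. ∎

With geometric discounting, $\mathrm dc=\delta(I-\delta P\Theta)^{-1}\mathrm dP\,\bar W$, where $\bar W_y=W_{y,1}(c_y)-W_{y,2}(c_y)$. This derivative has rank either $0$ or $Y$. Theorem 3 then requires only state dependence and a nonzero choice response.

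The proof also covers optimal stopping problems in which stopping ends the problem. There, (12) holds with $\theta_y$ the probability of continuing and $e_y=b_y(c_y)$, and the rank condition applies to $\theta$.

## 4 Empirical content

Although the distribution of utility is unknown, standard hypotheses about discounting restrict the first derivatives of the choice probabilities. Let $\Gamma_x$ be the derivative of the choice probabilities in all states other than $x$ with respect to the transition probabilities out of $x$.

**Theorem 4.** Suppose that $J\ge4$ and that Assumptions 1 and 2 hold. The following statements hold on an open and dense subset of any active branch.

(a) $\Gamma_x$ has rank one if and only if $D(t)=\beta\delta^t$ and $\tilde D(t)=\tilde\beta\delta^t$ for some $\beta$, $\tilde\beta$, and $\delta$.

(b) In that case, the blocks of $\Gamma_x$ that correspond to $Q_1(x),\dots,Q_K(x)$ are multiples of one matrix, with weights that sum to one. If $\beta\le\tilde\beta\le1$, these weights equal the observed choice probabilities in state $x$ if and only if $\beta=1$.

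*Proof.* For $y\ne x$, we have $\mathrm dp_y=H_y(\Delta_yV)\Delta_y\,\mathrm dV$. The stacked map $(\Delta_y)_{y\ne x}$ is generically injective. So $\Gamma_x$ has rank $\mathrm{rk}_x$, and (a) follows from Lemma 4.

If $r=1$, then $h_x=t\tilde f$ for a scalar $t$ that is linear in $\xi$. By (7), $a_x=t\delta\tilde V$ and $s_x=t\delta(1-\tilde\beta)H_xc_x$. By (9), the blocks are proportional and the first $K-1$ weights are
$$
\pi_x=\sigma_x(c_x)+(1-\tilde\beta)H_xc_x .
$$
The observed probabilities are $p_x=\sigma_x(\beta c_x/\tilde\beta)$. These coincide if $\beta=\tilde\beta=1$. Otherwise, $c_x\ne0$ and Assumption 1 give $c_x^\top(\pi_x-p_x)>0$. ∎

Part (b) is an envelope condition. A time-consistent agent values a change in the consequences of a future choice in proportion to how often she makes that choice. A present-biased agent gives extra weight to far-sighted choices, because she overpredicts them or because she wants her future selves to be pushed toward them. Excluded variation can therefore reveal the conflict between selves even if no commitment device is on offer.

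## 5 Scalar and discrete excluded variables

We now reduce the variation that is required. In this section, $J\ge4$ and all structures satisfy Assumptions 1 and 2. Call a pair $(S,S')$ *relevant* if $W_x(0)$ varies with $x$ and $S'$ is not equivalent to $S$. A set of transition laws is *identifying* for a class of structures if no relevant pair from the class rationalizes the same data on it.

An *analytic family* is indexed by an open subset of $\mathbb R^d$, with $W_x(w)$, $f(M)$, and $\tilde f(M)$ jointly analytic in their arguments and the index. The logit models of Abbring and Daljord and of Fang and Wang are examples.

**Theorem 5.**

(a) For a residual, and hence dense, set of curves in $C^\infty([0,1],\mathcal Q)$, the range of the curve is identifying for the class of all structures.

(b) If $L\ge2d+1$, almost every $L$-tuple of transition laws is identifying for a given analytic family with $d$ parameters.

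The count in (b) follows Sontag's (2002) argument for differential equations. We use the following properties of globally subanalytic sets (van den Dries and Miller, 1996).

- They include the subsets of a compact polytope that are cut out by equations analytic near it. They are closed under finite unions, complements, products, and projections.
- Each is a finite union of analytic submanifolds, and projections do not raise its dimension.
- In a globally subanalytic family of sets, the indices at which the set has dimension below a given number form a globally subanalytic set.
- The dimension of such a family is at most that of its index set plus the largest dimension of a member.

*Proof.* For a pair of structures, let $Z$ be the set of $Q$ at which they have equilibria with equal choice probabilities. Let $Z_j$ be the part of $Z$ on which all entries of $Q$ are at least $1/j$ and the equilibria can be taken with $|c|,|c'|\le j$. Each $Z_j$ is globally subanalytic. For a relevant pair, Theorem 2 and Corollary 1 show that $Z$ has empty interior. So each $Z_j$ has dimension below $N$.

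To prove (b), confine the indices of the two structures to compact boxes. Consider all pairs of indices for which $Z_j$ has dimension below $N$, together with $L$ points of $Z_j$. This set has dimension at most $2d+L(N-1)<LN$. Its projection on $\mathcal Q^L$ is therefore null. A countable union over boxes and $j$ gives the result.

To prove (a), let $q_1,\dots,q_N$ be affine coordinates on $\mathcal Q$. For a relevant pair, $Z$ is covered by countably many graphs $\{q_i=\phi(q_{-i}),\ q_{-i}\in C\}$. Here $C$ is a closed cube with rational center and radius, and $\phi$ is holomorphic and bounded by an integer $B$ on the concentric polydisc of twice that radius. If a curve lies in $Z$, Baire's theorem shows that it maps some nondegenerate closed interval $\mathcal I$ with rational endpoints into one such graph.

Fix $(i,C,B,\mathcal I)$. The set of curves for which such a $\phi$ exists is closed, by Montel's theorem. For a curve in this set, Cauchy's estimates bound each derivative of $q_i$ on $\mathcal I$ by a constant that depends only on the order, $C$, $B$, and $q_{-i}$. Every neighborhood of the curve contains curves with the same $q_{-i}$ that violate one of these bounds. So the set is nowhere dense. There are countably many $(i,C,B,\mathcal I)$, and they do not depend on the structures. ∎

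The order of the quantifiers matters. The exceptional curves and regimes do not depend on the true preferences. A researcher who draws $2d+1$ regimes from a density will, with probability one, identify every member of the family in which $W_x(0)$ varies with $x$.

## 6 Practical considerations

Our results support flexible specifications of both discounting and utility in applications with enough variation in transition probabilities. Because the whole structure is identified, so are the sets of equilibrium choice probabilities under new transition laws. Theorem 4 offers a check of the quasi-hyperbolic specification before any distribution is chosen.

Identification does not imply precision. The proofs use analytic continuation, and Theorem 5(a) uses fine features of the curve along which transitions vary. Example 1 suggests that naivety will be hard to measure if the density of the utility contrasts is nearly flat over the relevant range. We have not studied rates of estimation.

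Finally, we have maintained rational expectations about states, conditionally independent utility draws, and an excluded variable that is fixed over time and unrelated to preferences. The agent attributes one stationary strategy to all her future selves. This covers full naivety under quasi-hyperbolic discounting, but not under general discount functions. We leave open whether Theorem 2 holds with two or three states and whether Theorem 3 extends to naive agents.

## Appendix

### Proof of Lemma 4

Fix $x$ and let $q=\min\{r,3\}$. We reduce the claim to a single point of $\mathcal E$ and then construct one at which the feedback in (8) is weak.

*Reduction to one point.* Equations (7) and (8) make sense on all of $\mathcal E$, whether or not the implied $Q$ is nonnegative. Multiply the $q\times q$ minors of $\xi\mapsto(a_x,h_x(0))$ by the $q$-th power of the determinant of (8). By Cramer's rule, the results are polynomials in $\Delta$ with coefficients analytic in $(c,M)$.

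Represent $\tilde V$ by the vector that sums to zero and substitute
$$
\Delta=\Delta^\circ+(c-\Delta^\circ\tilde V)\tilde V^\top/|\tilde V|^2 .
$$
This maps the triples $(c,M,\Delta^\circ)$ with $\tilde V\neq0$ continuously onto $\mathcal E$. After multiplication by a power of $|\tilde V|^2$, we obtain analytic functions on the convex set of all triples. So, if the minors vanish on an open part of a branch, they vanish at every point of $\mathcal E$ at which (8) is nonsingular. It suffices to find one such point with $\mathrm{rk}_x\ge q$.

*Choice of utility flows.* Fix a unit vector $v\in\mathbb R^{K-1}$ and let $\omega_y(t)=t^2v^\top H_y(tv)v$. If $b(0)\ne0$, set $b^*=b(0)$.

Otherwise, note that $t\mapsto b_x(tv)$ is bounded and has derivative $-\omega_x(t)/t<0$ for $t>0$. It therefore has a limit below $b_x(0)$, and $\omega_x(t)\to0$ along some sequence $t\to\infty$. Let $b^*$ equal $b(0)$ with its $x$-th entry replaced by this limit.

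In both cases, $b^*\ne0$. Moreover, for each $\epsilon>0$ we can choose $c_x=tv$ with $\omega_x(t)\le\epsilon^2$, in such a way that $b_x(c_x)\to b^*_x$ as $\epsilon\to0$.

*Choice of $M$.* Write $\Lambda(h)=((Th)(M)b^*,h(0))$. For a power series $F$, let $R_F$ be the span of its shifts $T^iF$, $i\geq 0$, and let $r_F$ be the dimension of $R_F$. We claim that
$$
\dim\{\Lambda(F[\xi,x]):\xi\in\mathbb V^*\}\ge\min\{r_F,3\}\quad\text{for generic }M. \tag{14}
$$
Again, one $M$ suffices. Give it small real eigenvalues $\lambda_1,\dots,\lambda_n$ and an eigenbasis in which neither $b^*$ nor the indicator of $x$ has a zero coordinate. Then $F[\xi,x]$ covers the span of the functions $\ell(\lambda_i,\cdot)$, where
$$
\ell(\lambda,\zeta)=\sum_{i\ge0}\lambda^i(T^iF)(\zeta)=\frac{\zeta F(\zeta)-\lambda F(\lambda)}{\zeta-\lambda}.
$$
Moreover, $\Lambda(h)$ determines $h(\lambda_1),\dots,h(\lambda_n)$. So the dimension in (14) is at least the rank of the Löwner (1934) matrix $[\ell(\lambda_i,\lambda_j)]$. As $\lambda$ varies, the sections $\ell(\lambda,\cdot)$ span a space of dimension $r_F$.

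We bound this rank by a standard elimination. The kernel has the form
$$
\ell(\lambda,\zeta)=\frac{A_1(\zeta)A_2(\lambda)-A_1(\lambda)A_2(\zeta)}{\zeta-\lambda},
$$
with $A_1$ and $A_2$ analytic. If such a kernel vanishes on an interval of the diagonal, then $A_1$ and $A_2$ have a zero Wronskian and the kernel vanishes identically. Otherwise, pick a small $\lambda_1$ with $\ell(\lambda_1,\lambda_1)\ne0$.

A linear transformation of $(A_1,A_2)$ with determinant one leaves $\ell$ unchanged and can be chosen to give $A_1(\lambda_1)=0$ and $A_2(\lambda_1)=1$. Then $A_1(\zeta)=(\zeta-\lambda_1)\ell(\lambda_1,\zeta)$. It follows that the Schur complement
$$
\ell(\lambda,\zeta)-\ell(\lambda,\lambda_1)\ell(\lambda_1,\zeta)/\ell(\lambda_1,\lambda_1)
$$
has the same form, with $A_2$ replaced by $A_2-\ell(\lambda_1,\cdot)/\ell(\lambda_1,\lambda_1)$. The span of its sections has lost at most one dimension. We can therefore find $\min\{r_F,3\}\le n$ nonzero pivots in turn, which proves (14).

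Next, some linear combination $F$ of $f$ and $\tilde f$ has $r_F=r$. If $r=\infty$, one of $f$ and $\tilde f$ will do. Otherwise, consider the least common multiple of their minimal polynomials under $T$. Its degree is at least $r$, because it defines a linear recurrence that all of $R$ satisfies. Each of its finitely many proper monic divisors annihilates $f+t\tilde f$ for at most one $t$. Any other $t$ gives $r_F=r$.

Fix $M$ so that (14) holds for both $f$ and this $F$, the map $f(M)$ is invertible, and $\tilde V^*=\tilde f(M)b^*\ne0$. If $r_f\le2$, we also use Lemma 1 to make $h\mapsto h(M)b^*$ injective on the span of $R_f$ and $\tilde f$.

*Choice of $c$ and $\Delta$.* Let $j=\max\{q-r_f,0\}$. Take distinct states $y_1,\dots,y_j$ other than $x$ and vectors $\gamma_0,\dots,\gamma_j\in\mathbb V^*$ with $\gamma_i\tilde V^*\ne0$; we specify them below. For small $\epsilon$, set $c_{y_i}=t_iv$, where $t_i$ is the smallest positive solution of $\omega_{y_i}(t)=\epsilon$. Choose $c_x$ as above and set $c_y=0$ in all other states. Then $b(c)\to b^*$ as $\epsilon\to0$. Setting
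$$
\Delta_{y_i}=c_{y_i}\gamma_i/(\gamma_i\tilde V),\qquad \Delta_x=c_x\gamma_0/(\gamma_0\tilde V),
$$
and $\Delta_y=0$ in all other states gives a point of $\mathcal E$.

The determinant of (8) tends to one, and its solution is $\eta=\epsilon\,\eta_1(\xi)+o(\epsilon)$, where
$$
\eta_1(\xi)=\sum_{i=1}^j\frac{\gamma_i\phi_i(\xi)}{(\gamma_i\tilde V^*)^2}\,\gamma_i,\qquad 
\phi_i(\xi)=(Tf[\xi,y_i])(M)b^*-(\xi f(M))_{y_i}\tilde V^* .
$$
In particular, $(a_x,h_x(0))\to\Lambda(f[\xi,x])$ for every $\xi$. If $j=0$, (14) completes the proof.

Let $j>0$, so that $r_f\le2$ and $\tilde f\notin R_f$. By (14), $\xi\mapsto f[\xi,x]$ maps onto $R_f$, and $\Lambda$ is injective on $R_f$. The kernel $\mathcal K$ of $\xi\mapsto f[\xi,x]$ has dimension $n-r_f\ge j$. On $\mathcal K$, we have $(\xi f(M))_x=f[\xi,x](0)=0$. Because $f(M)$ is invertible, we can choose the $y_i\neq x$ so that the functionals $\xi\mapsto(\xi f(M))_{y_i}$ are independent on $\mathcal K$.

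Generic $\gamma_1,\dots,\gamma_j$ then have two properties.

1. The functionals $\gamma_i\phi_i$ are independent on $\mathcal K$. One instance suffices. If $\gamma_i$ annihilates $R_f(M)b^*$ and $\gamma_i\tilde V^*=1$, then $\gamma_i\phi_i(\xi)=-(\xi f(M))_{y_i}$.
2. The vectors $\Lambda(\tilde f[\gamma_i,x])$ are independent modulo $\Lambda(R_f)$. Indeed, by (14) for $F$, the space $\Lambda(R_f)$ and the vectors $\Lambda(\tilde f[\gamma,x])$, $\gamma\in\mathbb V^*$, together span at least $q$ dimensions.

Fix $\gamma_1,\dots,\gamma_j$ with both properties. By the first, there are $\xi_i\in\mathcal K$ with $\eta_1(\xi_i)=\gamma_i$. At $\xi_i$, we have $h_x=\tilde f[\eta,x]$ exactly, so that
$$
(a_x,h_x(0))/\epsilon\to\Lambda(\tilde f[\gamma_i,x]).
$$
The range of $\xi\mapsto(a_x,h_x(0))$ thus contains $r_f+j=q$ vectors with independent limits. Hence $\mathrm{rk}_x\ge q$ for small $\epsilon$. ∎
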